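\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Positive Ricci curvature in dimensions 6 and 7]{Free Circle Actions on 7-Manifolds and Positive Ricci Curvature on All Simply-Connected 6-Manifolds}
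\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, simply-connected 6-manifold carries a Riemannian metric of positive Ricci curvature. Consequently, every free circle action on a closed, simply-connected 7-manifold preserves such a metric. For spin manifolds with the cohomology ring of $S^2\times S^5$, this extends a theorem of Reiser from certain actions on 441 oriented diffeomorphism types to all actions on all 462 types that have one.
\end{abstract}

\maketitle

\section{Introduction and main results}

This article concerns the following question of Reiser \cite[Question 1.5]{Re26}. All manifolds and actions are smooth.

\begin{Question}\label{Q:main}
Does a given free circle action on a closed, simply-connected manifold preserve some Riemannian metric of positive Ricci curvature?
\end{Question}

Reiser studied it for a \emph{spin cohomology $S^2\times S^5$}, meaning a closed, simply-connected spin 7-manifold with the integral cohomology ring of $S^2\times S^5$. Building on work of Xu \cite{Xu25}, he proved the following.

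\begin{Theorem}[{\cite[Theorems A and B]{Re26}}]\label{T:Reiser}
Exactly $462$ of the $672$ oriented diffeomorphism types of spin cohomology $S^2\times S^5$s have a free circle action. On $441$ of them, infinitely many inequivalent free circle actions preserve a metric of positive Ricci curvature.
\end{Theorem}

This leaves open the other 21 types \cite[Question 1.6]{Re26}, as well as the remaining actions on the 441 types. Our first result settles both problems, with no assumption on cohomology.

\begin{theoremAlph}\label{T:A}
Every free circle action on a closed, simply-connected $7$-manifold preserves a Riemannian metric of positive Ricci curvature. The same holds for every free action of a compact connected Lie group on a closed, simply-connected manifold with $6$-dimensional orbit space.
\end{theoremAlph}

\begin{corollaryAlph}\label{C:B}
Every free circle action on each of the $462$ manifolds in Theorem~\ref{T:Reiser} preserves a Riemannian metric of positive Ricci curvature.
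\end{corollaryAlph}

By a theorem of Gilkey--Park--Tuschmann \cite{GPT98}, it is enough to find a metric of positive Ricci curvature on the orbit space. We do this for all possible orbit spaces.

\begin{theoremAlph}\label{T:C}
Every closed, simply-connected $6$-manifold admits a Riemannian metric of positive Ricci curvature.
\end{theoremAlph}

The manifold may be spin or non-spin, and its homology may have torsion. For scalar curvature, the corresponding statement is due to Gromov--Lawson \cite{GL80}. For Ricci curvature the problem is discussed in \cite{Re24}. Earlier examples include sphere bundles, Fano threefolds, the connected sums of Sha--Yang \cite{SY91} and Burdick \cite{Bu19,Bu20}, and Reiser's boundaries of plumbings along trees \cite{Re23,Re24}. Plumbings and sphere bundles supply the orbit spaces used in \cite{Re26}.

We write a given 6-manifold as a twisted double $X\cup_\varphi X$. Here $X$ has positive Ricci curvature and totally geodesic boundary $Y$, a connected sum of $S^3$-bundles over $S^2$. The twisted double has positive Ricci curvature whenever $\varphi$ preserves the path component of the boundary metric among metrics of positive Ricci curvature on $Y$. The main work, Theorem~\ref{T:G}, is to find enough such diffeomorphisms. We obtain them by cutting a summand out of $Y$ along a 4-sphere, moving it around the rest of $Y$, and gluing it back.

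The geometric tools are variants of known constructions: Perelman's gluing and necks \cite{Pe97}, their developments in \cite{BWW19,Bu19,Bu20,CN13}, and the surgery of Sha--Yang \cite{SY91}, which we use in a weighted form close to that of Reiser--Tripaldi \cite{RT24}. We prove the versions we need, since we use them in families and with symmetries. On the topological side we use the classification results of Jupp \cite{Ju73} and Kreck \cite{Kr99}. Jin \cite{Ji26} has identified the Torelli group of a spin $Y$ with a bordism group. We use the same mapping torus invariant, but not his theorem.

Section~\ref{S:prel} contains the preliminaries. Section~\ref{S:models} constructs $Y$ and $X$, and Section~\ref{S:sockets} shows how to move summands. Section~\ref{S:diff} produces the diffeomorphisms, and Section~\ref{S:proofs} proves the main results.

\section{Preliminaries}\label{S:prel}

Coefficients are integral unless indicated. Second fundamental forms refer to the outward normal, so that Euclidean balls have $\II>0$. A \emph{Ricci class} on a closed manifold is a path component of the space of metrics with $\Ric>0$.

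Parameters are chosen in the order stated, each small or large enough in terms of the earlier ones. All choices can be made uniformly on compact families. Hence any two sets of choices can be joined by a path, and the results are well defined up to deformation.

\subsection{Corners and gluing}

For a metric $dt^2+g_t$ on $\R\times\Sigma$, put $A=\frac12g_t^{-1}g_t'$. Then
\begin{equation}\label{E:cyl}
\begin{gathered}
\Ric(\partial_t,\partial_t)=-\tr A'-\tr A^2,\qquad \Ric(\partial_t,\cdot)=\operatorname{div}A-d\tr A,\\
\Ric|_{T\Sigma}=\Ric_{g_t}-A'-(\tr A)A.
\end{gathered}
\end{equation}

A continuous metric that is smooth on both sides of a closed hypersurface has a \emph{convex corner} there if the second fundamental forms of the two sides have positive semi-definite sum. We call a metric \emph{Ricci-positive} if it is smooth with $\Ric>0$ apart from finitely many disjoint convex corners. The next lemma is Perelman's gluing theorem \cite{Pe97}; see \cite{BWW19} for families.

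\begin{Lemma}\label{L:smooth}
A Ricci-positive metric can be smoothed to a metric with $\Ric>0$. The smoothing commutes with isometries. It applies to compact families, in which corners may appear and parallel corners may merge. So on a closed manifold a Ricci-positive metric has a Ricci class, which is constant in such families.
\end{Lemma}

\begin{proof}
In normal coordinates the metric is $dt^2+g_t$, and $g_t'$ jumps by $-2J_i\le0$ at finitely many times $t_i$. Let $\rho_\varepsilon$ be an even mollifier, supported in $[-\varepsilon,\varepsilon]$ and non-increasing on $[0,\varepsilon]$. Replace $g_t$ by $\rho_\varepsilon*g_t$. We cut off this change at a fixed distance from the corners, where it tends to zero in $C^2$.

The expressions \eqref{E:cyl} are affine in $g''$, $g'$ and the tangential derivatives of $g'$, except for the quadratic term
\[Q(g')=\tfrac14\tr(g'^2)\,dt^2+\tfrac12g'^2-\tfrac14\tr(g')\,g'.\]
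Their coefficients vary by $O(\varepsilon)$ on the support of the mollifier. With $m_i=\rho_\varepsilon(t-t_i)$, the new Ricci tensor is therefore
\[\rho_\varepsilon*\Ric+\sum_i m_i\bigl(J_i+\tr J_i\,dt^2\bigr)-4\sum_{i,j}v_{ij}\,Q(J_i,J_j)+O(\varepsilon).\]
Here $v_{ij}$ is the covariance of the indicator functions of $\{s>t_i\}$ and $\{s>t_j\}$ for the measure $\rho_\varepsilon(t-s)\,ds$. Monotonicity of $\rho_\varepsilon$ gives $0\le v_{ij}\le\varepsilon\min(m_i,m_j)$. The $J_i$ are bounded and non-negative, and $J_iJ_j+J_jJ_i\le J_i^2+J_j^2$. So the second sum is at most $C\varepsilon$ times the first, and $\Ric>0$ for small $\varepsilon$.
\end{proof}

In the next definition, the pieces and the path are rescaled so that $\Sigma$ has unit volume. We will do this without further mention.

\begin{Definition}
A \emph{gluing datum} with constant $\kappa>0$ consists of compact Ricci-positive $n$-manifolds $M_-$, $M_+$ with a common connected boundary $\Sigma$, and a path $h_s$ from the boundary metric of $M_-$ to that of $M_+$, such that
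\[\II_{M_-}>\kappa,\qquad \II_{M_+}>-\kappa,\qquad \Ric_{h_s}>(n-2)\kappa^2.\]
\end{Definition}

The neck in the following proof is of the kind used in \cite{Pe97} and \cite[Lemma 2.1]{CN13}.

\begin{Lemma}\label{L:glue}
A gluing datum determines a Ricci class on $M_-\cup_\Sigma M_+$, which is constant along paths of data. It is represented by a metric that agrees with the given one on $M_+$. If $h_s$ is constant, it is the class of the union of the two metrics.
\end{Lemma}

\begin{proof}
Moser's method gives a canonical isotopy that makes the volume form of $h_s$ independent of $s$. Choose $\kappa'\in(0,\kappa)$ with $\II_{M_+}>-\kappa'$. On $[1,e^L]\times\Sigma$ consider
\[dt^2+\phi(t)^2h_{s(t)},\qquad \phi(1)=1,\quad \phi'(t)=\kappa-(\kappa-\kappa')\frac{\log t}{L},\]
where $s(t)$ is a fixed function of $(\log t)/L$, equal to $0$ and $1$ near the respective ends. Then $\phi$ is comparable to $t$. Moreover $A=\phi'/\phi+S$, where $\tr S=0$, $S=O(L^{-1}t^{-1})$ and $S'=O(L^{-1}t^{-2})$.

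By \eqref{E:cyl}, the tensor $t^2\Ric$ has radial part at least $c/L-C/L^2$, tangential part at least $c-C/L$, and mixed part $O(1/L)$. It is positive definite for large $L$. Attaching $M_-$ and a rescaled $M_+$ to the two ends creates convex corners.

If $h_s$ is constant, we may truncate the neck at any $t\in[1,e^L]$, since $\phi'\ge\kappa'$. Letting $t\to1$ proves the last claim.
\end{proof}

\begin{Remark}\label{R:convex}
The lemma also applies when $\II_{M_\pm}\ge0$ and $\Ric_{h_s}>0$, a case treated in \cite{Bu20}. Multiply the metric of $M_-$ by $e^{2\varepsilon u}$, where $u$ vanishes on $\Sigma$ and has outward derivative $1$. Then take $\kappa$ small.
\end{Remark}

\subsection{Two deformations}

The first deformation narrows the metric near a point. The case $p=0$ is allowed.

\begin{Lemma}\label{L:conf}
Suppose that $f>0$ and $\Ric_g-p\nabla^2f/f>0$ near a point $x$ of an $m$-manifold, $m\ge3$. Let $\eta>0$ be small and then $r>0$ be small. There is a function $\phi$ of $\rho=d(x,\cdot)$, supported near $x$, constant on $B_r(x)$ and smooth outside it, with the following properties.
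\begin{enumerate}
\item For $t\in[0,1]$, the metric $e^{2t\phi}g$ satisfies the same inequality and has a convex corner along $\partial B_r(x)$.
\item Rescale $e^{2\phi}g$ so that $B_r(x)$ has radius $1$. As $r\to0$, its boundary converges smoothly to the unit sphere. The principal curvatures of the ball converge to $1$, and those of its complement to $-(1-\eta)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ near $\rho=0$. Put $u=\eta e^{\nu\rho}\chi(\rho)$ and $\phi'=-u/\rho$ for $\rho\ge r$. By the conformal change formula, our tensor changes by
\[(m-1)\frac{u'}{\rho}\,d\rho^2+\Bigl(\frac{u'}{\rho}+(m-2)\frac{2u-u^2}{\rho^2}\Bigr)(g-d\rho^2)+O\Bigl(\frac u\rho\Bigr).\]
The implied constant is independent of $\nu,\eta,r$ as long as $u\le1$. Fix $\nu$ larger than it. Where $\chi=1$ we have $u'=\nu u$, so the change is non-negative. Elsewhere it is $O(\eta)$. The same applies to $t\phi$. The claims about the boundary follow from $r\phi'(r+)=-u(r)\to-\eta$.
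\end{proof}

The second deformation shrinks orbits. Let $P$ be a compact manifold and $E\to P$ a Euclidean vector bundle of rank $p+1\ge2$. Let $Y(P,E)$ be the boundary of its disc bundle. This is the sphere bundle with the fibres over $\partial P$ collapsed to points.

If $E$ is trivial, $\Or(p+1)$ acts on $Y(P,E)$, and we call this action \emph{standard}. Its invariant metrics are the warped products $g+f^2ds_p^2$. Their Ricci tensor has no mixed part, and its horizontal and vertical parts are
\begin{equation}\label{E:warp}
\Ric_g-p\frac{\nabla^2f}{f}\qquad\text{and}\qquad-\frac{\Delta f}{f}+(p-1)\frac{1-|df|^2}{f^2}.
\end{equation}
For $\delta\in(0,1)$ and $\tau\ge0$, the \emph{sharpening} of such a metric replaces $f$ by
\[\Phi(f)=f\,(1+\tau f^2)^{-\delta/2}.\]
This is a slow version of a Cheeger deformation. Put $\vartheta=f\Phi'/\Phi\in[1-\delta,1]$.

\begin{Lemma}\label{L:sharp}
Sharpening preserves smoothness and convex corners. It lowers the Ricci curvature by at most $C\delta$, where $C$ is independent of $\tau$. On an invariant hypersurface it multiplies the principal curvatures in orbit directions by $\vartheta$, and leaves the others unchanged. The volume of the hypersurface decreases to $0$ as $\tau\to\infty$.
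\end{Lemma}

\begin{proof}
The function $\Phi$ is odd with $\Phi'(0)=1$, which gives smoothness. Since $\vartheta\le1$ is non-increasing in $f$, we have $\Phi''\le0$ and $\Phi\le f$. Now
\[\frac{\nabla^2\Phi(f)}{\Phi}=\vartheta\frac{\nabla^2f}{f}+\frac{\Phi''}{\Phi}df^2,\qquad \frac{1-|d\Phi(f)|^2}{\Phi^2}\ge\frac{1-|df|^2}{f^2}.\]
The tensor $\nabla^2f/f$ is bounded, being part of the curvature tensor. So \eqref{E:warp} gives the Ricci bound. The other claims follow from $d\log\Phi(f)=\vartheta\,d\log f$ and the formula for $\Phi$.
\end{proof}

\subsection{Simply-connected 6-manifolds}

Let $H$ be a finitely generated abelian group and $w\colon H\to\Z/2$ a homomorphism. Let $B(H,w)$ be the homotopy pullback of $\mathrm{BSO}\xrightarrow{w_2}K(\Z/2,2)\xleftarrow{w}K(H,2)$, and let $\Omega(H,w)$ be its sixth bordism group. An oriented manifold with a class $u\in H^2(\,\cdot\,;H)$ satisfying $w(u)=w_2$ has a $B(H,w)$-structure. The structure is unique if the manifold is simply-connected.

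Call a closed, oriented, simply-connected 6-manifold $N$ \emph{marked} if it comes with an isomorphism $H_2(N)\cong H$ taking $w_2$ to $w$. These are the normal 2-smoothings in $B(H,w)$. They represent every bordism class \cite[Proposition 4]{Kr99}.

\begin{Theorem}[{\cite[Theorem D]{Kr99}; see also \cite{Zh00}}]\label{T:Kreck}
Two marked manifolds with the same Euler characteristic and the same class in $\Omega(H,w)$ are diffeomorphic.
\end{Theorem}

For a free group $F$, a class in $\Omega(F,w)$ has two additive invariants: the symmetric trilinear cup product form $\mu$ on $F^*$, and the Pontryagin class $p_1\in F$. By Jupp \cite{Ju73}, a marked manifold is determined up to diffeomorphism by $(F,w,\mu,p_1)$ and $b_3$, and
\begin{equation}\label{E:Jupp}
\mu(W,W,W)\equiv W(p_1)\mod 48\qquad\text{for all }W\in F^*\text{ with }W\equiv w\bmod2.
\end{equation}
We write $\mu$ as the cubic polynomial $x\mapsto\mu(x,x,x)$, regarding elements of $F$ as linear functions on $F^*$. Call $l\in F$ \emph{even} or \emph{odd} according to $w(l)$. For even $l,b$ and odd $a$, the manifolds $\C P^3$ and $\C P^2\times S^2$ give classes with invariants
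\begin{equation}\label{E:gens}
\alpha_l=(l^3,4l),\qquad \beta_{a,b}=(3a^2b,3b).
\end{equation}

\begin{Lemma}\label{L:bordism}
Let $F$ be free.
\begin{enumerate}
\item A class in $\Omega(F,w)$ is determined by $(\mu,p_1)$.
\item A surjection $\pi\colon F\to H$ induces a surjection $\Omega(F,w\pi)\to\Omega(H,w)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Jupp's theorem, a marked manifold with $\mu=0$ and $p_1=0$ is a connected sum of linear $S^4$-bundles over $S^2$ and copies of $S^3\times S^3$. It bounds a handlebody with the same second homology, so it is null-bordant.

(2) Let $N$ be marked, with class $u\in H^2(N;H)$. The obstruction to lifting $u$ to $H^2(N;F)$ is a torsion class in $H^3(N;\ker\pi)$. By the Hurewicz theorem and the Whitney trick, the torsion of $H_3(N)$ is generated by disjoint embedded 3-spheres. Their normal bundles are trivial. By Poincar\'e duality the obstruction vanishes on their complement, so $u$ lifts there.

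Perform surgery on these spheres. The lift extends over the copies of $D^4\times S^2$. The class $u$ extends over the trace, which is $N$ with 4-cells attached. So the result of the surgery represents a preimage of $[N]$.
\end{proof}

Let $Y$ be a closed, oriented, simply-connected 5-manifold with $H_2(Y)=F$ free and $w_2(Y)=w$. Let $\psi$ be an orientation-preserving diffeomorphism acting trivially on $F$. Its mapping torus has $H^2(T_\psi)=F^*$, and so defines a class $[T_\psi]\in\Omega(F,w)$.

Suppose that $Y$ is a hypersurface in a closed 6-dimensional $B(H,w')$-manifold $N$, inducing $\pi\colon F\to H$. Cutting $N$ along $Y$ and regluing by $\psi$ gives $N'$ with
\begin{equation}\label{E:reglue}
[N']=[N]\pm\pi_*[T_\psi].
\end{equation}
Indeed, attach $Y\times D^1\times D^1$ to $(N\sqcup T_\psi)\times[0,1]$. The resulting bordism is homotopy equivalent to $N\cup_YT_\psi$, and the class $u$ extends over it because $H^1(Y)=0$. In particular, $\psi\mapsto[T_\psi]$ is a homomorphism. Conjugating $\psi$ by an orientation-preserving diffeomorphism $\varphi$ changes $[T_\psi]$ by $\varphi_*$.

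\section{The hypersurface and its fillings}\label{S:models}

\subsection{Admissible pairs}

\begin{Definition}
Let $P$ be compact and $p\ge2$. A pair $(g,f)$ on $P$ is \emph{$p$-admissible} if the following hold.
\begin{enumerate}
\item The function $f$ is positive in the interior and zero on $\partial P$.
\item Near each boundary component, $g+(f/c)^2ds_p^2$ is smooth on $Y(P,\R^{p+1})$ for some constant $c>0$.
\item $\Ric_g-p\nabla^2f/f>0$ on $P$, including in the limit at $\partial P$.
\end{enumerate}
We allow $g+f^2ds_p^2$ to have convex corners. \emph{Admissible} means $2$-admissible.
\end{Definition}

For fixed $g$, the $p$-admissible functions form a convex set in the variable $\log f$, because $\nabla^2f/f=\nabla^2\log f+(d\log f)^2$.

Extend the constants $c$ to a smooth positive function on $P$ that is locally constant near $\partial P$, and put
\[f_\tau=\frac fc\,\bigl(1+\tau c^{-2/\delta}f^2\bigr)^{-\delta/2}.\]
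Given $E\to P$ of rank $p+1$, choose a metric connection that near $\partial P$ is pulled back from $\partial P$ along normal geodesics.

\begin{Lemma}\label{L:model}
For small $\delta$ and then large $\tau$, the connection metric on $Y(P,E)$ with base $g$ and fibres of radius $f_\tau$ is Ricci-positive. Its Ricci class is independent of the choices, and is constant along paths of $p$-admissible pairs.
\end{Lemma}

\begin{proof}
Suppose first that the connection is flat. At points of $\partial P$, condition (3) and the $\Or(p+1)$-symmetry show that $g+(f/c)^2ds_p^2$ has $\Ric>0$. Near $\partial P$ our metric is a sharpening of this one, so Lemma~\ref{L:sharp} applies.

On the remaining compact set, $\tau^{\delta/2}f_\tau\to f^{1-\delta}$ smoothly as $\tau\to\infty$. There the horizontal part of \eqref{E:warp} is positive for small $\delta$, and the vertical part tends to infinity since $p\ge2$. So the Ricci curvature has a positive lower bound independent of large $\tau$.

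Now let the connection have curvature $\Theta$. By O'Neill's formulas \cite[9.36]{Be87}, this adds terms bounded by a constant times
\[f_\tau^2|\Theta|^2+f_\tau\bigl(|\nabla\Theta|+|\Theta(\nabla\log f_\tau,\cdot)|\bigr).\]
The last norm is bounded, since near $\partial P$ the form $\Theta$ vanishes on the normal direction and the tangential derivatives of $\log f$ are bounded. As $f_\tau\to0$ uniformly, the added terms tend to zero. All estimates hold in compact families.
\end{proof}

The next lemma is a local form of Sha--Yang surgery; compare \cite{SY91,Re23,RT24}.

\begin{Lemma}\label{L:hole}
Let $(g,f)$ be $p$-admissible on $P^m$, where $(m,p)$ is $(3,2)$, $(3,3)$ or $(4,2)$. Let $x$ be an interior point, away from corners. Then the complement of a small ball about $x$ has a $p$-admissible pair that equals $(g,f)$ away from $x$. The construction works in families and commutes with isometries. Moreover:
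\begin{enumerate}
\item If $m=3$ and the pair is admissible for both $p=2$ and $p=3$, the new pair can be chosen to be so too.
\item Let $(m,p)=(4,2)$. Suppose that $x$ lies on the fixed hypersurface of a reflection preserving the pair, and that the restricted pair is admissible. Then the construction can be chosen to restrict to the 3-dimensional one.
\end{enumerate}
\end{Lemma}

We call this \emph{adding a hole} at $x$.

\begin{proof}
Let $q''=\frac\gamma2q^{-\gamma-1}$ with $q(0)=1$ and $q'(0)=0$. Then $q'^2=1-q^{-\gamma}$, so $q'\to1$. For the metric $dt^2+q^2ds_{m-1}^2$ and the function $q'$, the tensor in condition (3) has radial and tangential eigenvalues
\[\tfrac\gamma2\bigl(p(\gamma+1)-(m-1)\bigr)q^{-\gamma-2},\qquad \bigl(m-2-\tfrac\gamma2(p+1)\bigr)q^{-\gamma-2}.\]
In the three cases these are positive for $\gamma$ in $(0,\frac23)$, $(0,\frac12)$ and $(\frac12,\frac43)$, respectively. Since $q$ is even, condition (2) holds at $t=0$.

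Apply Lemma~\ref{L:conf} at $x$, leaving $f$ unchanged. Choose $T$ with $q'(T)>1-\eta$, and rescale the model on $[0,T]$ so that its outer boundary is the unit sphere. There its principal curvatures exceed $1-\eta$, and the outward derivative of $\log q'$ is positive.

On the rescaled sphere $\partial B_r(x)$, as $r\to0$, the function $f/f(x)$ tends to $1$ and its normal derivative tends to $0$. So, after multiplying $q'$ by a constant, a $C^2$-small change of the model matches the metric and $f$ on $\partial B_r(x)$. Make this change by a linear cut-off in $t$. Replacing the ball by the model creates a convex corner.

Near that corner, $g+\varepsilon^2f^2ds_p^2$ is Ricci-positive for small $\varepsilon$. Smooth it equivariantly by Lemma~\ref{L:smooth}. For (1) take $\gamma=\frac14$, and for (2) take $\gamma=\frac35$. In both cases choose the other parameters to work for both tensors.
\end{proof}

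\begin{Lemma}\label{L:product}
Add two antipodal holes to the round $S^3$ with $f=1$. The result is joined through admissible pairs to $(ds_2^2+dt^2,\sin t)$ on $S^2\times[0,\pi]$.
\end{Lemma}

\begin{proof}
After scaling, the pair is $(q(t)^2ds_2^2+dt^2,f(t))$ with $t\in[0,\pi]$. The radial inequality $q''/q+f''/f<0$ is convex in $(\log q,\log f)$, and is unchanged when $q$ is multiplied by a constant $\lambda$. The tangential eigenvalue is $(\lambda q)^{-2}$ plus bounded terms independent of $\lambda$. So we decrease $\lambda$ from $1$ to a small value, interpolate the logarithms linearly to $(\lambda,\sin t)$, and increase $\lambda$ to $1$.
\end{proof}

\subsection{The manifold $Y$}

Let $k\ge8$. Let $P$ be the round $S^3$, with $f=1$, with $k+1$ holes added. Its oriented boundary spheres give classes $l_0,\dots,l_k$ with sum zero. The classes $l_1,\dots,l_k$ form a basis of $F=H_2(P)$.

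Let $w\colon F\to\Z/2$ vanish on $F_0=\langle l_2,\dots,l_k\rangle$. So either $w=0$, or $l_0$ and $l_1$ are odd. Let $E\to P$ be the rank 3 bundle with $w_2(E)=w$, and put $Y=Y(P,E)$. The disc bundle of $E$ is a 6-dimensional handlebody with handles of index $0$ and $2$. Hence $Y$ is simply-connected, $H_2(Y)=F$ and $w_2(Y)=w$.

Let $\cc$ be the Ricci class on $Y$ given by Lemma~\ref{L:model}.

\begin{Proposition}\label{P:filling}
Let $0\le\ell<k$. Then $Y$ bounds a simply-connected manifold $X$ with $\Ric>0$, whose boundary is totally geodesic with metric in $\cc$. The map $F\to H_2(X)$ is onto with kernel $\langle l_{k-\ell+1},\dots,l_k\rangle$, and $\chi(X)=1+k-2\ell$.
\end{Proposition}

\begin{proof}
Let $P_0$ have only the holes $0,\dots,k-\ell$. By Lemma~\ref{L:hole}(1) we may take its pair $(g,f)$ to be $2$- and $3$-admissible. Lemma~\ref{L:model} gives a smooth metric $g+f_\tau^2ds_3^2$ with $\Ric>0$ on $Y(P_0,\R^4)$.

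The quotient by $\Or(3)\subset\Or(4)$ is a 4-manifold $\widehat P\cong P_0\times D^1$ with an admissible pair. The reflection in the last coordinate has fixed set $P_0$. There the pair restricts to $(g,f_\tau)$, which is admissible and is joined to $(g,f)$ by convexity.

Add the other $\ell$ holes at points of $P_0$, using Lemma~\ref{L:hole}(2). Pull $E$ back from $P_0$, and choose a reflection-invariant connection. Lemma~\ref{L:model} gives a closed 6-manifold with $\Ric>0$ and an isometric reflection. Its fixed set is $Y$, with a metric in $\cc$. Let $X$ be one half.

Before adding the holes, this half is the disc bundle of $E$ over $P_0$. Each new hole attaches a 3-handle along a fibre sphere, which is null-homotopic in the disc bundle. So $X\simeq P_0\vee\bigvee_\ell S^3$, and the map on $H_2$ is induced by $P\subset P_0$.
\end{proof}

Let $G$ be the group of orientation-preserving diffeomorphisms of $Y$ that preserve $\cc$. Let $\Gamma$ be the group of automorphisms of $F$ that preserve $w$. The next two sections prove the following.

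\begin{Theorem}\label{T:G}
\begin{enumerate}
\item The homomorphism $G\to\Gamma$ is onto.
\item Every element of $\Omega(F,w)$ is $[T_\psi]$ for some $\psi\in G$ that acts trivially on $F$.
\end{enumerate}
\end{Theorem}

\section{Plugs and sockets}\label{S:sockets}

We borrow the word \emph{socket} from Burdick, although our definition differs from his.

\begin{Definition}
A \emph{socket} with constant $\kappa>0$ on a closed 5-manifold $Y'$ consists of an embedding $\iota\colon D^5\to Y'$, a Ricci-positive metric on the complement of the open disc, and a path $h_s$ from the standard round metric on $S^4$ to the boundary metric. We require $\II>-\kappa$ and $\Ric_{h_s}>3\kappa^2$, with the unit volume normalisation.

A \emph{plug} is a compact Ricci-positive 5-manifold $\Lambda$ with strictly convex boundary $S^4$, together with a path of metrics with $\Ric>0$ from its boundary metric to the standard one.
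\end{Definition}

For each compact family of plugs there is a $\kappa_0>0$ such that any of them forms a gluing datum with any socket $\sigma$ of constant less than $\kappa_0$. We denote the resulting Ricci class on $(Y'\setminus\iota(D^5))\cup\Lambda$ by $\Lambda*\sigma$. A path of such sockets identifies the glued manifolds up to isotopy, and this identification preserves the class. For example, we may rotate $\iota$ along a path in $\SO(5)$.

A Ricci-positive metric on $Y'$ and an orthonormal frame at a point $x$, away from corners, determine a \emph{basic socket}. Apply Lemma~\ref{L:conf} with $p=0$ and remove $B_r(x)$. Use normal coordinates for $\iota$, the straight segment for $h_s$, and
\[\kappa=(1-\eta/2)\operatorname{vol}(S^4,ds_4^2)^{1/4}.\]
For small $r$ the socket inequalities hold, and the removed ball satisfies $\II>\kappa$. Basic sockets exist in compact families, and their metrics and discs are invariant under all isometries fixing $x$.

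We call a socket \emph{invariant} if its metric and disc are invariant under a standard action.

\begin{Lemma}\label{L:sharpsocket}
For small $\delta$, the sharpenings of an invariant socket form a path of sockets, $\tau\in[0,\infty)$, whose constants decrease to $0$.
\end{Lemma}

\begin{proof}
Normalise the original boundary to have unit volume. Let $h^\tau$ be its sharpening, with volume $v_\tau$. By Lemma~\ref{L:sharp}, for small $\delta$ the metric stays Ricci-positive, $\II>-\kappa$ persists, and $\Ric_{h^\tau}>3\kappa^2$ for all $\tau$.

Put $\kappa_\tau=\kappa v_\tau^{1/4}$, and extend the old path by $h^{\tau'}$, $0\le\tau'\le\tau$. After normalising volumes we have $\II>-\kappa_\tau$, and $h^{\tau'}$ has Ricci curvature greater than $3\kappa_{\tau'}^2\ge3\kappa_\tau^2$.
\end{proof}

\begin{Proposition}\label{P:transport}
Suppose that two sockets with constants less than $\kappa_0$ are joined by a path of $\Or(2)$-invariant sockets with arbitrary constants. Then they are joined by a path of sockets with constants less than $\kappa_0$, which uses the same discs.
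\end{Proposition}

\begin{proof}
Choose $\delta$ small for the whole path, and then $\tau$ so large that all the sharpened sockets have constant less than $\kappa_0$. Sharpen the first socket, follow the sharpened path, and undo the sharpening at the end.
\end{proof}

Now let $(g,f)$ be admissible on a 3-manifold $P'$, let $E'\to P'$ have rank 3, and let $x\in\partial P'$. Scale $f$ so that $c=1$ near $x$, and take the connection to be flat there. Near $x$, the metric $g+f^2ds_2^2$ is smooth with $\Ric>0$.

The conformal change in the basic socket at $x$ is $\Or(3)$-invariant, so it defines a path of admissible pairs with a corner. For small $\delta$ and large $\tau$, Lemma~\ref{L:model} and the proof of Lemma~\ref{L:sharpsocket} therefore give a socket $\sigma_\tau(x)$ on $Y(P',E')$. Its constant tends to $0$ as $\tau\to\infty$, uniformly on compact families of data.

Next we define the plugs. Let $Q=D^5/\Or(3)$, a 3-dimensional half-ball, and fix a ball $B$ in its interior. Remove from $B$ small balls indexed by a finite set $I$. On the rest of $Q$, choose a rank 3 bundle trivialised along the hemispherical face. Let $\Lambda$ be its sphere bundle, with the fibres collapsed over the flat face and over the boundaries of the holes. Then $\partial\Lambda=S^4$.

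An \emph{adapted frame} at $x$ is a pair of orthonormal bases of $T_x\partial P'$ and $E'_x$. It identifies a neighbourhood of $x$ in $P'$ with $Q$. It thus identifies $(Y(P',E')\setminus D^5)\cup\Lambda$ with $Y(P'',E'')$, where $P''$ is $P'$ with the holes $I$ added.

\begin{Proposition}\label{P:plug}
There is a plug structure on $\Lambda$ with the following property. For all $(P',g,f,E')$, all $x\in\partial P'$ and all adapted frames, the Ricci class on $Y(P'',E'')$ given by Lemmas~\ref{L:hole} and~\ref{L:model} is $\Lambda*\sigma_\tau(x)$ for all large $\tau$.
\end{Proposition}

\begin{proof}
We may deform the pair and move the holes without changing the class. So make the conformal change at $x$, and add the holes inside the quotient of $B_r(x)$. Take the connection to be flat near the corner. Then apply Lemma~\ref{L:model}.

Outside the corner we see the metric of $\sigma_\tau(x)$. Inside we see a metric on $\Lambda$ with $\II>\kappa_\tau$, by Lemma~\ref{L:sharp} and since $\delta$ is small. These pieces and the constant path form a gluing datum with constant $\kappa_\tau$. By Lemma~\ref{L:glue} it represents the class in question.

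Deform the constant path into the one that runs backwards along the socket's path to the round metric and then returns. All these paths satisfy the required Ricci bound. The datum now consists of a plug and the socket $\sigma_\tau(x)$. Keeping this plug fixed, we may increase $\tau$ in the socket.

It remains to see that all plugs obtained in this way lie in one path component. Apart from the choices of parameters, holes and connection, the plug depends only on the germ of $g+f^2ds_2^2$ at $x$. In normal coordinates given by the adapted frame, this is an $\Or(3)$-invariant germ on $\R^2\times\R^3$ with $\Ric>0$ at the origin. Such germs form a convex set, because the Gauss lemma is linear in the metric and the curvature at the origin is linear in its second derivatives. Carrying out the construction along a segment, with $r$ uniformly small, joins any two of the plugs. For large $\tau$, the constant of $\sigma_\tau(x)$ is small enough for this whole path.
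\end{proof}

\begin{Remark}\label{R:local}
The deformations in this proof are local. Away from $x$ and the holes, the metrics differ only by an overall scale and by the values of $\delta$ and $\tau$.
\end{Remark}

\section{Diffeomorphisms that preserve the Ricci class}\label{S:diff}

We apply Proposition~\ref{P:plug} to $Y$ as follows. Choose $I\subset\{0,\dots,k\}$ and $i\notin I$. Let $P'$ be $S^3$ with the holes not in $I$, and let $x$ lie on its $i$-th boundary sphere. Place the holes in $I$ near $x$, and put $Y'=Y(P',E')$. Then
\[\cc=\Lambda*\sigma_\tau(x),\qquad F=H_2(\Lambda)\oplus H_2(Y').\]
The first summand is spanned by the $l_n$ with $n\in I$. The $i$-th boundary sphere of $P'$ has class $l_i+\sum_{n\in I}l_n$, and the others have their old classes.

\subsection{The action on homology}

\begin{proof}[Proof of Theorem~\ref{T:G}(1)]
We construct three kinds of elements of $G$. In the formulas, the basis vectors among $l_1,\dots,l_k$ that are not mentioned are fixed.

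\emph{Exchanging holes.} Two holes of the same parity can be exchanged by moving them in $S^3$. The monodromy lies in $G$. The holes $0$ and $1$ give
\begin{equation}\label{E:m1}
l_1\mapsto-l_1-l_2-\dots-l_k.
\end{equation}

\emph{Rotating a plug.} Take $I=\{1\}$. Reverse one tangent vector and one vector of $E'_x$ in the adapted frame. The new frame is again adapted, and the two frames are joined by a path in $\SO(5)$. By Proposition~\ref{P:plug}, both describe $\cc$. They identify $Q$ with a part of $P'$ with opposite orientations. So we obtain an element of $G$ acting as $-1$ on $H_2(\Lambda)$ and as the identity on $H_2(Y')$. For $i=0$ and $i=2$ this gives, respectively,
\begin{equation}\label{E:m2}
l_1\mapsto-l_1\qquad\text{and}\qquad l_1\mapsto-l_1,\quad l_2\mapsto l_2+2l_1.
\end{equation}

\emph{Moving a plug.} Let $i=0$, and let the complement of $I$ be $\{0,j\}$ or $\{0,j,m\}$ with $j,m\ge2$. Then $E'$ is trivial. After replacing $f$ by some $f_\tau$, we may assume that $g+f^2ds_2^2$ is smooth with $\Ric>0$ on all of $Y'$.

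The subgroup $\Or(2)\subset\Or(3)$ acts in the standard way. Its fixed set is the double of $P'$, which is connected. Let $x'$ be any other point of $\partial P'$. Undo the sharpening of $\sigma_\tau(x)$, move the basic socket along the fixed set to $x'$, and sharpen again. This is a path of $\Or(2)$-invariant sockets. By Proposition~\ref{P:transport}, it can be replaced by a path that preserves $\Lambda*\sigma$.

Now exchange the holes $0$ and $j$ of $P'$, carrying the socket along, and then move the socket back to its starting position. The monodromy lies in $G$. It fixes $H_2(\Lambda)$ and exchanges the classes of the two boundary spheres of $P'$. In the two cases we obtain
\begin{equation}\label{E:m3}
l_j\mapsto-l_j\qquad\text{and}\qquad l_j\mapsto-l_j-l_m.
\end{equation}

The maps \eqref{E:m3} generate $\GL(F_0)$. Together with \eqref{E:m1} and \eqref{E:m2} they give $l_2\mapsto l_2+2l_1$ and all maps $l_1\mapsto\pm l_1+b$ with $b\in F_0$. If $w=0$, we also exchange the holes $1$ and $2$, and obtain all of $\GL(F)$.

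Let $w\ne0$. Using $\GL(F_0)$, any odd primitive vector can be brought to the form $n_1l_1+n_2l_2$. The operations $n_2\mapsto n_2\pm n_1$ and $n_1\mapsto n_1\pm2n_2$ reduce it to $\pm l_1$ by the Euclidean algorithm. The stabiliser of $l_1$ in $\Gamma$ is generated by $\GL(F_0)$ and $l_2\mapsto l_2+2l_1$. So we obtain all of $\Gamma$.
\end{proof}

\subsection{A twist along a 2-sphere}

\begin{Proposition}\label{P:alpha}
Some $\psi\in G$ acts trivially on $F$ and has $[T_\psi]=\pm\alpha_{l_2}$.
\end{Proposition}

\begin{proof}
Let $i=0$, and let the complement of $I$ be $\{0,2\}$. By Lemma~\ref{L:product}, we may take the socket on the product $Y'=S^2\times S^3$, where $[S^2]=\pm l_2$. Then $\cc$ has a representative containing a Riemannian product $M_-=S^2\times D^3$ with totally geodesic boundary. Here $D^3$ is the half of the sharpened $S^3$ opposite to the socket.

Let $\gamma\colon D^3\to\SO(3)$ be the identity near the boundary and generate $\pi_3(\SO(3))$. Put $\psi(y,z)=(\gamma(z)y,z)$ on $M_-$, and extend by the identity.

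Shrink the factor $S^2$, interpolate between the trivial connection over $D^3$ and its pullback by $\psi$, and expand $S^2$ again. If the fibre is small enough, these metrics have $\Ric>0$ \cite[9.70]{Be87}. Their boundaries are totally geodesic products of round spheres, and the boundary metrics trace out a path followed by its reverse. So Lemma~\ref{L:glue} and Remark~\ref{R:convex} show that $\psi\in G$.

The mapping torus is obtained from $S^1\times Y$ by regluing $S^2\times D^4$ with the generator of $\pi_3(\SO(3))$. It is therefore bordant to the union of $S^1\times Y$ and the $S^2$-bundle over $S^4$ with this clutching map. That bundle is $\C P^3$, with a line as fibre, and $S^1\times Y$ has trivial invariants.
\end{proof}

\subsection{A twist in the non-spin case}

For $w\ne0$ the classes $\alpha_l$ do not generate $\Omega(F,w)$. We need one more diffeomorphism.

\begin{Proposition}\label{P:beta}
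Let $w\neq0$ and $b=l_2+\dots+l_k$. There are $a\in F$ with $F=\Z a\oplus F_0$, and $\psi\in G$ acting trivially on $F$, such that
\begin{equation}\label{E:xi}
[T_\psi]=\xi_{a,b}=\bigl(n_0a^3+3n_1a^2b+3n_2ab^2+n_3b^3,\ m_0a+m_1b\bigr)
\end{equation}
with integer coefficients and $n_1=\pm1$.
\end{Proposition}

\begin{proof}
Take $I=\{2,\dots,k\}$ and $i=0$. By Lemma~\ref{L:product}, we may take $Y'$ to be the non-trivial $S^3$-bundle over the unit sphere $S^2$, with structure group $\SO(3)$.

Write the fibre as $S^3\subset\R\oplus\R^3=\C\oplus\C$. The poles $z_\pm$ fixed by $\Or(3)$ lie in the first copy of $\C$. Let $h_\tau$ be the sharpened fibre metric, so that $h_0$ is round. The socket is at $(o,z_+)$ for some $o\in S^2$. Let $D$ be the cap of radius $\pi/4$ about $o$. Choose the connection to be flat on a neighbourhood of $D$, and put $U=D\times S^3$.

\emph{Step 1: two ways of closing off $U$.} We first record two curvature computations.

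Consider a connection metric with totally geodesic fibres, over a fixed surface scaled by $\lambda$. Suppose that the Killing fields of the structure group have length $O(\varepsilon)$. By \cite[9.36]{Be87}, its Ricci tensor differs from that of the local product by $O(\varepsilon^2\lambda^{-4})$ in the diagonal blocks and by $O(\varepsilon\lambda^{-3})$ off the diagonal. If base and fibre have positive Ricci curvature, then
\begin{equation}\label{E:bundle}
\Ric>0\quad\text{for all }\lambda\ge1\text{ if $\varepsilon$ is small, and for any fixed $\varepsilon$ if $\lambda$ is large.}
\end{equation}

Next, take a fibre metric
\begin{equation}\label{E:coh}
d\rho^2+q(\rho)^2d\theta_1^2+f(\rho)^2d\theta_2^2,\qquad \rho\in[0,T],\quad q(0)=f(T)=0,
\end{equation}
on $S^3$. Form the bundle over the sphere of radius $R$ associated with the Hopf bundle and its standard connection, where the structure group rotates $\theta_1$. The Ricci tensor is diagonal, with eigenvalues
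\[\frac1{R^2}-\frac{q^2}{8R^4},\qquad-\frac{q''}q-\frac{f''}f,\qquad-\frac{q''}q-\frac{q'f'}{qf}+\frac{q^2}{8R^4},\qquad-\frac{f''}f-\frac{q'f'}{qf}.\]
So the metric is Ricci-positive provided that
\begin{equation}\label{E:concave}
q,f\text{ are concave},\qquad q'\ge0\ge f',\qquad f''/f<0,\qquad q^2<8R^2.
\end{equation}

Now suppose that we have a metric on $U$, possibly with a socket or holes, that near $\partial U$ is the product with fibre $h_\tau$. Attach the collar
\begin{equation}\label{E:collar}
dt^2+\tfrac t2\,d\theta^2+h_{s(t)},\qquad t\in[1,e^L].
\end{equation}
Here $s(t)$ runs from $\tau$ to $0$, and is a fixed function of $(\log t)/L$ that is constant near the ends. By \eqref{E:cyl}, the Ricci curvature is $(4t^2)^{-1}+O(L^{-1}t^{-2})$ in both base directions. It has a positive lower bound on the fibre, and its mixed part is $O(L^{-1}t^{-1})$. So it is positive for large $L$. The corner at $t=1$ is convex, since $\cot(\pi/4)>\frac12$. We close off the collar in one of two ways.
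\begin{itemize}
\item[(A)] Attach a bundle with fibre $h_0$ over a hemisphere of matching size. Use a $\mathrm U(1)$-connection of Euler number $1$, flat near the boundary, acting on the first copy of $\C$. This is Ricci-positive by \eqref{E:bundle}.
\item[(B)] Attach the part $\rho\le\pi/2$ of the metric given by \eqref{E:coh}, with $R=\frac12$, $q=\sin\rho$ and $f$ a multiple of $\cos(\varepsilon\rho)$. This is $V\times S^1$, where $V=\C P^2\setminus D^4$, and its boundary is the product of the unit 3-sphere and a circle. Choose the multiple to match the collar, and $\varepsilon$ so small that the corner is convex.
\end{itemize}
This gives sockets $\sigma^A_\tau(z_+)$ and $\sigma^B_\tau(z_\pm)$, whose constants tend to $0$ as $\tau\to\infty$. Let $Y_B$ be the closed manifold in case (B).

\emph{Step 2: the original socket is joined to $\sigma^A_\tau(z_+)$ by a deformation outside $U$.} First deform $S^2\setminus D$ to a hemisphere, through spherical caps with the same boundary circle. Then insert \eqref{E:collar} with constant fibre $h_\tau$. Let its length grow from zero, rescaling the hemisphere to match. These metrics are Ricci-positive by \eqref{E:bundle}, since $\tau$ is large.

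Next let the path of fibre metrics on the collar grow until it ends at $h_0$, using its endpoint as the fibre over the hemisphere. The fibre there is now round. As $\pi_1(\SO(4))=\Z/2$, the bundle is isomorphic, relative to the boundary, to the one in (A). So we may interpolate the two $\SO(4)$-connections. These metrics are Ricci-positive by \eqref{E:bundle}, since $L$ is large.

\emph{Step 3: the three sockets are joined by $\Or(2)$-invariant paths.} In case (A), let $\Or(2)\subset\Or(3)$ act on the second copy of $\C$. In case (B), let $\Or(2)$ act on $D$, on the coordinate $\theta$ of the collar, and on the factor $S^1$. Both actions are standard. Decreasing $\tau$ to $0$ gives paths of invariant sockets. They end at basic sockets for two Ricci-positive metrics $g_A$ and $g_B$.

The metric $g_A$ is a connection metric with round fibres over a positively curved sphere. Smooth the corners of the base, near which the connection is flat. Enlarge the base, and then deform it to a round sphere and the connection to the standard one. By \eqref{E:bundle} we reach the metric given by \eqref{E:coh} with round fibre and $R$ large.

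The metric $g_B$ is also of this form, with $R=\frac12$ and with $q=1$ on the collar and on $U$. It satisfies \eqref{E:concave}. Increase $R$, rescale the round fibre so that the two intervals $[0,T]$ agree, and interpolate $(q,f)$ linearly. Conditions \eqref{E:concave} persist for large $R$.

In this path, $\Or(2)$ always acts on $\theta_2$. Basic sockets at points of its connected fixed set therefore join the two ends. Likewise, for $g_B$ we can move a basic socket from $(o,z_-)$ to $(o,z_+)$ within the fixed set $\{o\}\times S^3$.

By Steps 2 and 3 and Proposition~\ref{P:transport}, we may identify $Y$ with $(Y_B\setminus D^5)\cup\Lambda$ so that $\cc=\Lambda*\sigma^B_\tau(z_+)$ and $H_2(\Lambda)=F_0$. Let $a$ be the class of $\C P^1\subset V$, which generates $H_2(Y_B)$.

\emph{Step 4: a loop.} Apply Proposition~\ref{P:plug} to the product $S^2\times S^3$, at both points $(o,z_\pm)$. Use adapted frames that induce the same orientation of $P'$ and the same trivialisation of $E'$. By Remark~\ref{R:local}, all the metrics involved can be restricted to $U$ and closed off by (B).

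We obtain the following loop of Ricci-positive manifolds. Turn the plug at $z_+$ into holes. Move the ball $B$ containing the holes through the interior of $D\times[0,\pi]$ to the other end. Turn the holes into a plug at $z_-$. Finally, move the socket and its frame back to $z_+$, using Step 3 and Proposition~\ref{P:transport}. Let $\psi\in G$ be the monodromy.

Let $Z$ be the part of $\Lambda$ over $B$, so that $\partial Z=\partial B\times S^2$. Topologically, we have described a loop of embeddings $e_t\colon B\times S^2\to U$. The mapping torus $T_\psi$ is obtained from $S^1\times Y_B$ by replacing their trace with $S^1\times Z$. Since $F_0$ is represented in $Z$ and $a$ in $V$, the map $\psi$ acts trivially on $F$.

Let $K\cong S^1\times S^2$ be the trace of the core sphere. Its meridian $\partial B\times\{\mathrm{pt}\}$ has class $b$. The projection $K\to U\to S^3$ has degree $\pm1$. Indeed, while the holes move, the core sphere sweeps through the parallels of $S^3$ from near $z_+$ to near $z_-$. During the rest of the loop it stays in small discs centred on an arc.

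\emph{Step 5: the invariants.} The second homology of the complement of $K$ is generated by $a$ and the meridian, and its first homology is $\Z$. So a class $y\in H^2(T_\psi)$ that vanishes on $a$ and $b$ is supported in the interior of $S^1\times Z$. Since $H^1(Z)=H^1(Z,\partial Z)=0$, it is pulled back from $H^2(Z,\partial Z)$. The restrictions to $S^1\times Z$ of $p_1$ and of all classes of degree two are also pulled back from $Z$. As $\dim Z=5$, we get $\mu(y,\cdot,\cdot)=0$ and $y(p_1)=0$. Thus $[T_\psi]$ has the form \eqref{E:xi}.

Let $e\in F^*$ satisfy $e(a)=1$ and $e(F_0)=0$. Up to sign, it is Poincar\'e dual to $\C P^1\times T^2\subset V\times S^1\times S^1\subset T_\psi$. So $e^2$ is dual to $\pm\{z\}\times T^2$, and we may take $z$ to be a generic point of $\partial V=S^3$.

In $S^1\times Y_B$, this torus bounds the solid torus formed by the discs through $D\times\{z\}$. By the degree computation, that solid torus has intersection number $\pm1$ with $K$. Hence the torus is homologous to $\pm b$ in $T_\psi$. This gives $n_1=\pm1$.
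\end{proof}

\subsection{The mapping tori generate the bordism group}

\begin{proof}[Proof of Theorem~\ref{T:G}(2)]
Let $\Omega'\subset\Omega(F,w)$ be the subgroup of classes $[T_\psi]$, with $\psi\in G$ acting trivially on $F$. By part (1), it is $\Gamma$-invariant. By Lemma~\ref{L:bordism}(1), we may compute with the pairs $(\mu,p_1)$.

Let $l$ be even and lie in the span of at most three of $l_1,\dots,l_k$. As $k\ge8$, there are four other even basis vectors $c_1,\dots,c_4$. Put $c_S=\sum_{n\in S}c_n$. For non-empty $S\subset\{1,\dots,4\}$, the vector $l+c_S$ lies in the $\Gamma$-orbit of $l_2$. So $\alpha_{l+c_S}\in\Omega'$ by Proposition~\ref{P:alpha}. Since $\alpha_l$ is a polynomial of degree three in $l$, we have
\[\sum_S(-1)^{|S|}\alpha_{l+c_S}=0,\]
and hence $\alpha_l\in\Omega'$.

By \eqref{E:Jupp}, a class with $\mu=0$ has $p_1=24l$ with $l$ even. We have $(0,24l)=8\alpha_l-\alpha_{2l}$. Letting $l$ run through a basis of $\ker w$ shows that $\Omega'$ contains all classes with $\mu=0$. It remains to cancel $\mu$. Write $\mu_{ijm}$ for its values on the basis dual to $l_1,\dots,l_k$.

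\emph{The case $w=0$.} Polarising \eqref{E:Jupp} gives $\mu_{iij}\equiv\mu_{ijj}\bmod2$. We cancel the $\mu_{ijm}$ with distinct indices using $\alpha_{l_i+l_j+l_m}$. We then cancel the pairs $(\mu_{iij},\mu_{ijj})$ using $\alpha_{l_i\pm l_j}$, and the $\mu_{iii}$ using $\alpha_{l_i}$.

\emph{The case $w\ne0$.} Adding \eqref{E:Jupp} for $W+2y$ and $W-2y$ shows that $\mu(W,y,y)$ is even. In particular, $n_2$ in \eqref{E:xi} is even, and so are all $\mu_{1ii}$.

Let $a$ be $l_1$ or $l_1+l_i$, and let $b$ be $0$, $2l_1$ or $l_j$, where $i,j\ge2$. Choose the $c_n$ away from $l_i$ and $l_j$. For $S\ne\emptyset$, the pair $(a,b+c_S)$ lies in the $\Gamma$-orbit of the pair in Proposition~\ref{P:beta}. The same fourth difference therefore gives $\xi_{a,b}\in\Omega'$. Now
\[\xi_{a,b}-\xi_{a,0}-\tfrac{n_2}2\bigl(\alpha_{2a+b}-\alpha_{2a}-\alpha_b\bigr)-n_3\alpha_b-(n_1-2n_2)\beta_{a,b}\]
has $\mu=0$, so $(n_1-2n_2)\beta_{a,b}\in\Omega'$. Also
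\[8\beta_{a,b}=\alpha_{2a+b}-\alpha_{2a-b}+6\alpha_b-\alpha_{2b}\in\Omega'.\]
As $n_1-2n_2$ is odd, we conclude that $\beta_{a,b}\in\Omega'$.

For distinct $i,j\ge2$, we now cancel $\mu_{1ij}$ using $\beta_{l_1+l_i,l_j}$. We cancel the even numbers $\mu_{1ii}$ using $\beta_{l_1+l_i,l_i}$, and then $\mu_{11i}$ using $\beta_{l_1,l_i}$. We cancel the even number $\mu_{111}$ using $\alpha_{2l_1}-\beta_{l_1,2l_1}$, whose cubic form is $2l_1^3$.

The remaining form involves only $F_0$. By \eqref{E:Jupp} it again satisfies $\mu_{iij}\equiv\mu_{ijj}\bmod2$, so it can be cancelled as in the first case.
\end{proof}

\section{Proof of the main results}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Let $N$ be a closed, simply-connected 6-manifold. Orient it, and put $H=H_2(N)$, $w'=w_2(N)$ and $b_3(N)=2d$. Choose a surjection $F_1\to H$ from a free abelian group of rank at least $8$, and let $K_1$ be its kernel. Put
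\[F=F_1\oplus K_1\oplus\Z^d,\qquad K=0\oplus K_1\oplus\Z^d.\]
Let $\pi\colon F\to H$ be the given map on $F_1$ and zero on $K$, and let $w=w'\pi$. Choose a basis $l_1,\dots,l_k$ of $F$ that begins with a basis of $F_1$ and ends with one of $K$, and has $w(l_n)=0$ for $n\ge2$. Let $Y$ be the corresponding 5-manifold, and let $X$ be the filling from Proposition~\ref{P:filling} with kernel $K$.

The automorphism $(x,y,z)\mapsto(x+y,y,z)$ of $F$ preserves $\pi$, and hence $w$. By Theorem~\ref{T:G}(1) it is induced by some $\varphi\in G$. The twisted double $N_\varphi=X\cup_\varphi X$ is simply-connected, and the Mayer--Vietoris sequence gives
\[H_2(N_\varphi)=F/(K+\varphi_*K)=F/\ker\pi=H.\]
Its second Stiefel--Whitney class restricts to $w$ on $Y$, so it equals $w'$. Thus $N_\varphi$ is marked. Moreover,
\[\chi(N_\varphi)=2\chi(X)=2(1+\rk F_1-\rk K_1-d)=2+2b_2(N)-b_3(N)=\chi(N).\]

By Lemma~\ref{L:bordism}(2), Theorem~\ref{T:G}(2) and \eqref{E:reglue}, some $\psi\in G$ acts trivially on $F$ and satisfies $[N_{\varphi\psi}]=[N]$ in $\Omega(H,w')$. The manifold $N_{\varphi\psi}$ is again marked and has the same Euler characteristic. By Theorem~\ref{T:Kreck} it is diffeomorphic to $N$.

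Both copies of $X$ have $\Ric>0$ and totally geodesic boundary. Since $\varphi\psi\in G$, the two boundary metrics are joined by a path of metrics with $\Ric>0$. Lemma~\ref{L:glue} and Remark~\ref{R:convex} give a metric of positive Ricci curvature on $N_{\varphi\psi}\cong N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A} and Corollary~\ref{C:B}]
The action makes the manifold a principal bundle over a closed 6-manifold. The base is simply-connected because the group is connected, so it has a metric with $\Ric>0$ by Theorem~\ref{T:C}.

By \cite{GPT98}, a principal bundle with compact connected structure group over a closed manifold with $\Ric>0$ has an invariant metric with $\Ric>0$, provided that its total space has finite fundamental group. This proves Theorem~\ref{T:A}. Corollary~\ref{C:B} is a special case.
\end{proof}

\end{document}
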